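\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}

\begin{document}

\title{Macroscopic loops in the loop $O(n)$ model on $\Z^d$, $d\ge3$, at small $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The loop $O(n)$ model gives the weight $\lambda^{\#\text{edges}}\,n^{\#\text{loops}}$ to each family of disjoint self-avoiding polygons. Its loops are exponentially small when $\lambda<1/\mu$, where $\mu$ is the connective constant. We prove that on $\Z^d$, $d\ge3$, for every $\lambda>1/\mu$ and all small enough $n>0$, there is with high probability a loop that fills a positive fraction of the volume. Thus the model has a phase transition, and its critical threshold satisfies
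$$\lambda_c(n)\longrightarrow 1/\mu\qquad\text{as }n\to0 .$$
This answers a question of Taggi. The proof rests on a concentration inequality derived from the BEST theorem, and uses neither reflection positivity nor correlation inequalities.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{configuration} on a finite graph $G$ is a set $\kappa$ of edges in which every vertex has degree zero or two. It is a union of disjoint cycles, called \emph{loops}. For $\lambda,n>0$, the loop $O(n)$ model is the probability measure
$$\PP_{G,\lambda,n}(\kappa)\ \propto\ \lambda^{|\kappa|}\,n^{\#\{\text{loops of }\kappa\}}.$$
It goes back to \cite{DMNS}, and the first problem it poses is to decide for which parameters the loops are long.

On the hexagonal lattice much is known. Loops are short for large $n$ \cite{DPSS}, while large loops occur in various parts of the range $1\le n\le2$ \cite{DGPS,CGHP,GHZ}; see also the survey \cite{PS}. In three dimensions, simulations and field theory predict a phase with loops of length proportional to the volume \cite{LDGB,NCSOS}. Such a phase has been established by reflection positivity for several related models \cite{T22,QT,KTW}. The infrared bounds used there require that an edge may be traversed twice, which the loop $O(n)$ model forbids. Long loops are now also known in the interchange process \cite{ES,Kl} and in the loop representation of the quantum Heisenberg ferromagnet \cite{OAI}. To our knowledge, macroscopic loops had not been established for the loop $O(n)$ model itself on $\Z^d$, $d\ge3$, at any $n>0$.

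Let $|\mathcal P_x|$ be the length of the loop through $x$, or zero if there is none. A \emph{domain} is an induced subgraph of $\Z^d$. Following Taggi \cite{T18}, let $\lambda_c(n)$ be the supremum of the $\lambda$ for which $\sup_{G,x}\EE_{G,\lambda,n}e^{t|\mathcal P_x|}$ is finite for some $t>0$, with $G$ ranging over finite domains. He proved that $\lambda_c(n)>1/\mu$ for all $n>0$. He asked whether $\lambda_c(n)$ is finite in $d\ge3$, and predicted that it is for small $n$. We prove the prediction in a strong form. Write $\Lambda_r=[-r,r]^d\cap\Z^d$.

\begin{theorem}\label{thm}
Let $d\ge3$ and let $J\subset(1/\mu,\infty)$ be compact. There is $c_0>0$ with the following property. For every $\delta>0$ there is $n_0>0$ such that, for every $n\in(0,n_0]$, all large enough $L$ and all $\lambda\in J$,
$$\PP_{G,\lambda,n}\big(\text{some loop has at least $c_0L^d$ vertices in $\Lambda_L$}\big)\ \ge\ 1-\delta .$$
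Here $G$ is any finite domain containing $\Lambda_L$, or any torus of side at least $2L+2$.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge3$. Then $\lambda_c(n)\to1/\mu$ as $n\to0$. Moreover, for $\lambda>1/\mu$ and $n$ small enough, in every infinite-volume limit of the torus measures the origin lies on a bi-infinite path with positive probability.
\end{corollary}

The proof has three ingredients. The first is local surgery that never increases the number of loops, so that its cost stays bounded as $n\to0$. It provides a well-connected network of \emph{switches}, at which two strands can be reconnected. The second is a concentration inequality on such a network: a single loop is very unlikely to cover one set and avoid another if the electrical resistance between the two sets is small. The third is an induction on scales. A loop that fills one box, but not the next larger one, must avoid a sparse set on the frontier of the region it fills. The loop itself supplies the low resistance that makes this unlikely.

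The idea of exposing the loops that miss a given set, and analysing the remainder by determinants, appears in \cite{OAI,Kl}. Those papers rely on negative correlation, which they prove for oriented loops of weight $2$ and $1$ respectively. Our oriented loops have the small weight $n/2$, and Lemma~\ref{lem:best} replaces negative correlation. The identity \eqref{eq:rotor} in its proof is a form of the rotor-walk identity of Holroyd and Propp \cite{HP}. We also draw on the routing of networks in space \cite{KB}, the filling of holes by polygons \cite{DKY}, sprinkling \cite{BT}, isoperimetry in perforated lattices \cite{Sa}, and renormalisation by embedded binary trees as in \cite{Ra}.

Our $n_0$ is not explicit and depends on $J$. We do not determine the full range of $n$ with macroscopic loops, nor do we show that they appear immediately above $\lambda_c(n)$.

Section~\ref{s:surgery} contains the surgery, Section~\ref{s:best} the concentration inequality, and Section~\ref{s:proof} the proof of Theorem~\ref{thm}.

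\section{Local surgery}\label{s:surgery}

Throughout, $d\ge3$, $\lambda\in J$ and $n\le1$. Constants $c,C>0$ depend only on $d$ and $J$ unless stated otherwise. An edge is \emph{inside} a set $B$ if both its endpoints are in $B$. We write $\kappa_B$ for the graph of occupied vertices of $B$ and occupied edges inside $B$. \emph{Given the outside of $B$} means given the state of all edges not inside $B$. All statements apply to translates of the sets involved, and are uniform in $G$, $n$ and the conditioning.

\begin{lemma}[Routing]\label{lem:route}
There is $\varepsilon_0>0$ such that the following holds for large $r$. Let $\mathcal S$ be a family of at most $\varepsilon_0r^{d-1}$ disjoint paths. Suppose that each endpoint lies either in $\Lambda_{r/2}$ or outside $\Lambda_r$, and call the latter endpoints terminals. Then there is $\mathcal S'\subset\mathcal S$, containing all paths that meet $\Lambda_{r/2}$, such that every pairing of the terminals of $\mathcal S'$ is realised by disjoint paths. These paths avoid $\mathcal S\setminus\mathcal S'$ and use only edges inside $\Lambda_r$ and edges of $\mathcal S$.
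\end{lemma}

\begin{proof}
Let $W=\Lambda_{r/4}$. We first find a set $Z$ of at least $cr^{d-1}$ vertices, just below the bottom face of $W$, such that any disjoint pairs in $Z$ can be joined by disjoint paths through $W$.

Let $m$ be even and place vertical wires at the horizontal positions $2z$, $z\in\{1,\dots,m\}^{d-1}$. Every permutation $\pi$ of the indices is a product of $2d-3$ permutations, each changing one coordinate. Indeed, write $z=(z_1,z')$ and join $z'$ to $\pi(z)'$ for each $z$. This bipartite multigraph is $m$-regular, so it has a proper edge colouring with $m$ colours. Change $z_1$ to the colour of its edge, correct $z'$ by induction, and then correct $z_1$.

A permutation $\sigma$ changing only the first coordinate is realised within height $m+2$. At height $z_1$, the wire $z$ steps by $\boldsymbol e_2$, runs parallel to $\boldsymbol e_1$ until its first coordinate is $2\sigma(z)_1+1$, steps by $-\boldsymbol e_2$, and resumes climbing. At height $m+1$ all wires step by $-\boldsymbol e_1$. The other coordinates are treated alike. Hence we can make the two wires of each pair neighbours and join them. The construction fits in $W$ with $m\ge cr$.

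Now take the union of $\Lambda_r$ and the paths of $\mathcal S$, and delete $W$. In this graph let $X$ be a smallest vertex set separating the terminals from $Z$, so $|X|\le2\varepsilon_0r^{d-1}$. Let $P$ be the set of vertices reachable from a terminal without meeting $X$. We claim that $P\cup X$ avoids $\Lambda_{r/2}$.

For small $\varepsilon_0$, most vertical segments from $Z$ to the bottom of $\Lambda_r$ avoid $X$, and hence $P$. So $P$ misses a fixed fraction of $\Lambda_r\setminus W$. The relative isoperimetric inequality in $\Lambda_r\setminus W$ therefore gives $|A|^{1-1/d}\le C|\partial A|$ for all $A\subset P\cap\Lambda_r$. With $v_t=|P\cap\Lambda_t|$, we get $v_r^{1-1/d}\le C\varepsilon_0r^{d-1}$.

For $r/2\le t\le r$, the set $(X\setminus\Lambda_{t-1})\cup(P\cap\Lambda_t\setminus\Lambda_{t-1})$ also separates the terminals from $Z$. Thus $|X\cap\Lambda_{t-1}|\le v_t-v_{t-1}$. Taking $A=P\cap\Lambda_{t-2}$ gives $v_{t-2}^{1-1/d}\le C(v_t-v_{t-2})$, so $v_t^{1/d}\ge v_{t-2}^{1/d}+c$ whenever $v_{t-2}\ge1$. If $P$ met $\Lambda_{r/2+1}$ we would have $v_r\ge cr^d$, which is false for small $\varepsilon_0$. Each vertex of $X$ is a terminal or is adjacent to $P$, so the claim follows.

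By Menger's theorem there are disjoint paths to $Z$, one from each vertex of $X$, that avoid $P$. Leave untouched the paths of $\mathcal S$ that lie in $P\cup X$ and have at most one vertex in $X$. Let $\mathcal S'$ consist of the others. From each terminal of $\mathcal S'$, follow its path to its first vertex in $X$. These vertices are distinct. Continue along the Menger paths to $Z$, and realise the pairing in $W$.
\end{proof}

The next lemma needs no bound on the number of paths. An \emph{orthant} is a class of $\Z^d$ under the relation of having the same set $\{i:x_i\ge0\}$. Put $\bar x_i=\max(x_i,-1-x_i)$, $\|x\|=\sum_i\bar x_i$ and $O_r=\{x:\|x\|\le r\}$.

\begin{lemma}[Merging]\label{lem:merge}
There are $r_*,C_*$ such that, for $r\ge r_*$, every configuration can be changed inside $O_r$ so that:
\begin{enumerate}[(i)]
\item the loops having an edge inside $O_r$, if any, are replaced by at most one loop, and no other loop is created;
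\item the result lies in the event $F_r$ that at most $C_*$ components of $\kappa_{O_r}$ meet more than one orthant.
\end{enumerate}
Consequently $F_r$ has probability at least $c(r)>0$ given the outside of $O_r$.
\end{lemma}

\begin{proof}
Delete all edges inside $O_r$. Besides loops, this leaves paths whose endpoints, called \emph{tips}, lie on the sphere $\|x\|=r$. We extend the paths inwards one sphere at a time, joining some tips but closing no loop.

Suppose the tips lie on $\|x\|=t>\lfloor r/d\rfloor$. For a tip $x$, let $i$ be the first index maximising $\bar x_i$, let $s=\sum_{j\ne i}\bar x_j$, and put $K=4d$. For $j\ne i$, the tip sends mass $\bar x_j/\max(s,K)$ to the neighbour with $\bar x_j$ lowered by one. It sends the remaining mass $(1-s/K)^+$ to the neighbour with $\bar x_i$ lowered by one. These moves preserve the orthant and, for large $r$, the index $i$. A site of the next sphere with parameter $s$ therefore receives at most
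$$\frac{s+d-1}{\max(s+1,K)}+\Big(1-\frac sK\Big)^+\le\frac54 .$$
By shifting mass around cycles, we may assume that the edges carrying mass form a forest on tips and receiving sites. Root each tree at a site.

Process the tips from the leaves upwards. A tip with an unclaimed child site takes that site. Otherwise its \emph{bunch} consists of itself, its child sites, and the bunches of the tips that claimed them. If the bunch has at least three tips, set it aside. If not, the tip \emph{claims} its parent site. A claiming tip either is a leaf, or has a single child site, which receives mass $1$ from a leaf. In both cases it sends at least $3/4$ to its parent, so no site is claimed twice.

Extend each tip outside the bunches set aside to the site that it took or claimed. Then treat those bunches in turn. Each is a tree with at least three tips, in which every site has exactly two neighbours. So it has a site whose two tips are not currently the ends of one path. Join these two tips through that site, and extend every other tip of the bunch one step towards it in the tree. This completes the step.

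In each step $s$ decreases if $s\ge K$, and it never increases. Initially $s\le r-r/d$. So at $t=\lfloor r/d\rfloor$ all tips have $s<K$, and their number is at most a constant $C_*$. Put $r'=\lfloor t/2d\rfloor$ and extend each tip parallel to its axis $i$ until it enters $\Lambda_{r'/2}$. These segments are disjoint. Lemma~\ref{lem:route}, applied to them, lets us close all remaining paths into a single loop. This gives (i) and (ii).

Since $n\le1$, the change multiplies the weight by at least a constant depending on $r$, and it is boundedly many-to-one. The last assertion follows.
\end{proof}

The assumption $\lambda>1/\mu$ is used only in the following lemma.

\begin{lemma}[Holes]\label{lem:hole}
Let $s\le r$. Given the outside of $\Lambda_{2r}$, the probability that $\kappa$ meets $\Lambda_r$ but misses some cube of side $s$ in $\Lambda_r$ is at most $Cr^{2d}e^{-cs}$. The probability that $\kappa$ misses $\Lambda_r$ is at most $Cn^{-1}e^{-cr}$.
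\end{lemma}

\begin{proof}
We may assume that $s$ is large. Let $m$ be the largest even integer below $s/2$, and let $p_m$ be the number of polygons of length $m$ through the origin. By Hammersley's theorem \cite{Ha}, $p_m^{1/m}\to\mu$ along even $m$. Hence $p_m\lambda^m\ge e^{cs}$.

Take $\kappa$ in the first event and any such polygon. Place the polygon at the centre of the empty cube and translate it by unit steps towards an occupied vertex of $\Lambda_r$. Stop just before it first meets $\kappa$. It is then rooted at some $x$ and adjacent to some occupied vertex $y$. Add it to $\kappa$ and apply Lemma~\ref{lem:merge} in $y+O_{r_*}$. The result has no more loops than $\kappa$, so its weight is at least $c\lambda^m$ times that of $\kappa$. We recover $\kappa$ and the polygon from the result, the points $x,y$, and the edges inside $y+O_{r_*}$ before merging. This proves the first bound. For the second, insert a polygon of length about $r/2$, at the cost of one factor $n$.
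\end{proof}

Let $N_r$ be the number of components of $\kappa_{\Lambda_{2r}}$ that are paths and meet $\Lambda_r$.

\begin{lemma}[Few crossings]\label{lem:few}
For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for large $r$ and given the outside of $\Lambda_{3r}$, the probability that $N_r>\varepsilon r^{d-1}$ is at most $e^{-c_\varepsilon r^d}$.
\end{lemma}

\begin{proof}
We first show that the conditional expectation of $N_r$ is $o(r^{d-1})$, uniformly. Suppose instead that it is at least $\varepsilon r^{d-1}$ along a sequence of parameters and conditionings with $r\to\infty$. Recentre at a uniform point of $\Lambda_{2r}$ and take a subsequential weak limit $\mathbb Q$. It is translation invariant. By Lemma~\ref{lem:merge}, each $F_\rho$ with $\rho\ge r_*$ has $\mathbb Q$-probability at least $c(\rho)$ given the outside of $O_\rho$.

For an occupied directed edge $e$, let $X_m(e)$ be the displacement after $m$ steps along $\kappa$, starting with $e$. Advancing one step and recentring is an invertible measure-preserving map on the pairs $(\kappa,e)$ with $e$ leaving the origin. By Birkhoff's theorem, $v(e)=\lim X_m(e)/m$ exists almost surely, and reversing $e$ changes its sign.

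Each path counted by $N_r$ contains a subpath with displacement at least $r$. The sum of $|X_m(e)|$ along this subpath is at least $mr-Cm^2$. Thus the $\mathbb Q$-mean of $\sum_{e}|X_m(e)|/m$, over occupied edges leaving the origin, is at least $c\varepsilon$ for every $m$. Hence there is $\sigma\in\{\pm1\}^d$ such that $\sigma\cdot v>0$ with positive probability.

Say that $e$ \emph{escapes} if $\sigma\cdot X_m(e)>0$ for all $m\ge1$, and that it is \emph{fast} if also $\sigma\cdot v(e)>0$. A directed path with $\sigma\cdot v>0$ has a fast edge at the last minimum of $\sigma\cdot x$. So fast edges have positive density.

Let $\Phi$ be the part of the sphere $\|x\|=\rho$ in the orthant with signs $\sigma$. The maximum of $\sigma\cdot x$ over $O_\rho$ is attained on $\Phi$. Call an occupied edge leaving $O_\rho$ from $\Phi$ \emph{stray} if it does not escape and its path does not make its first return to $O_\rho$ in $\Phi$. A stray edge at distance more than $\sqrt\rho$ from the other orthants has $\sigma\cdot X_m>0$ for all $1\le m\le\sqrt\rho$, yet does not escape. The density of such edges tends to zero as $\rho\to\infty$. So the expected number of stray edges is $o(\rho^{d-1})$, whereas the expected number of fast edges starting in $\Phi$ is of order $\rho^{d-1}$.

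For large $\rho$, then, with positive probability the fast edges from $\Phi$ outnumber the stray edges by more than $2C_*$. This event depends only on the outside of $O_\rho$, so it occurs together with $F_\rho$ with positive probability. On their intersection, follow $\kappa$ backwards from each fast edge from $\Phi$. Continue until reaching a component of $\kappa_{O_\rho}$ that meets another orthant, or leaving $O_\rho$ by a stray or escaping edge. The first outcome occurs at most $2C_*$ times, and each stray edge is reached at most once. So some fast edge leads to an escaping edge. The resulting bi-infinite path has $\sigma\cdot v>0$ in one direction and $\sigma\cdot v\ge0$ in the other, a contradiction.

Now fix $\rho$ such that the conditional expectation of $N_\rho$ is at most $\varepsilon'\rho^{d-1}$. Let $N_\rho(x)$ be its translate to $x$. Then $N_r\le C(\rho/r)\sum_xN_\rho(x)$, where the sum is over $x\in\rho\Z^d$ with $x+\Lambda_{2\rho}\subset\Lambda_{2r}$. Split these $x$ into $7^d$ classes with disjoint boxes $x+\Lambda_{3\rho}$, and apply the Azuma--Hoeffding inequality in each class. This gives $N_r\le C\varepsilon'r^{d-1}$ outside an event of probability exponentially small in $r^d$.
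\end{proof}

\section{The BEST theorem and concentration}\label{s:best}

Let $H$ be a finite directed multigraph with vertex set $V$. Assume that each vertex has in-degree and out-degree both $1$ (a \emph{simple} vertex) or both $2$. A \emph{transition system} matches the incoming and outgoing edges at each vertex, and so partitions the edges into circuits.

For $\phi:V\to\mathbb R$, the \emph{energy} $\En(\phi)$ is the minimum of $\sum_e i(e)^2$ over real flows $i$ with divergence $\phi$. Its square root satisfies the triangle inequality. Energies and effective resistances ignore the directions of the edges. For $\phi$ supported on simple vertices and a circuit $\gamma$, put $\phi(\gamma)=\sum_{v\in\gamma}\phi(v)$.

An edge $e$ runs from $e^-$ to $e^+$. Let $\nabla f(e)=f(e^-)-f(e^+)$ and $\Delta f(v)=\sum_{e^-=v}\nabla f(e)$. Since in-degrees equal out-degrees,
\begin{equation}\label{eq:dirichlet}
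\langle f,\Delta f\rangle=\tfrac12\sum_e\nabla f(e)^2 .
\end{equation}
Let $U$ be a set of simple vertices meeting every component. Write $\Delta_U$ for $\Delta$ with the rows and columns of $U$ deleted, and $\mathcal T(U)$ for the set of transition systems whose circuits all meet $U$. Cutting such a system at $U$ gives one trail starting from each vertex of $U$.

The following statement is the BEST bijection \cite{AB}, applied after identifying $U$ to one vertex, together with the directed matrix-tree theorem.

\begin{theorem}[BEST]\label{thm:best}
Fix an order on $U$, run the trails in this order, and record the last edge used to leave each $v\notin U$. This is a bijection from $\mathcal T(U)$ to the spanning forests directed towards $U$. The number of these forests is $\det\Delta_U$. If the edges carry weights, the total weight of the forests is the corresponding weighted determinant.
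\end{theorem}

Let $g_U=\Delta_U^{-1}$, extended by zero on $U$. For $f=g_U(\cdot,w)$, equation \eqref{eq:dirichlet} reads $\sum_e\nabla f(e)^2=2f(w)$. Since $f(w)^2\le\operatorname{Res}(w,U)\sum_e\nabla f(e)^2$, Cramer's rule gives, for simple $w\notin U$,
\begin{equation}\label{eq:green}
|\mathcal T(U\cup\{w\})|\,/\,|\mathcal T(U)|=g_U(w,w)\le2\operatorname{Res}(w,U).
\end{equation}
The inequality holds for every vertex $w$.

\begin{lemma}\label{lem:best}
Let $D,R$ be sets of simple vertices meeting every component, and let $\rho\ge1$ satisfy $\operatorname{Res}(v,R)\le\rho$ for all $v$. Let $\phi$ be supported on simple vertices, with $\En(\phi)\le E$. Sample from $\mathcal T(D)$ with probability proportional to $\theta^{\#\{\text{circuits}\}}$, where $\theta>0$. Then
$$\PP\big(\phi(\gamma)\ge\tfrac12\text{ for some circuit }\gamma\big)\le\Big(\frac{8|V|}{|R|}\Big)^{|R|}(1+4\theta\rho)^{|D|}\exp\Big(-\frac1{144\rho E}\Big).$$
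\end{lemma}

\begin{proof}
As $\phi$ sums to zero on each component, we can solve $\Delta u=\phi$. By \eqref{eq:dirichlet} and the Cauchy--Schwarz inequality, $\frac12\sum_e\nabla u(e)^2=\langle u,\phi\rangle\le2E$. At a non-simple vertex $v$ with outgoing edges $e_v,e_v'$, put $t_v=\nabla u(e_v)=-\nabla u(e_v')$. Then $\sum_vt_v^2\le2E$. For a forest $F$, let $W(F)$ be the sum of $\nabla u(e)$ over its edges that leave non-simple vertices.

Fix a set $U\supset R$ of simple vertices and a subset $I\subset U$. Consider two orders on $U$ that agree within $I$ and within $U\setminus I$. The first puts $I$ first and the second puts $I$ last. A system in $\mathcal T(U)$ gives forests $F_1,F_2$ by Theorem~\ref{thm:best}. Suppose that the trails from $I$ make up a circuit $\gamma$. Then
\begin{equation}\label{eq:rotor}
2\phi(\gamma)=W(F_1)-W(F_2).
\end{equation}
Indeed, $\nabla u$ sums to zero along $\gamma$. The simple vertices contribute $\phi(\gamma)$ to this sum, and the vertices visited twice contribute zero. The two forests differ exactly at the non-simple vertices visited once. There $F_2$ uses the edge of $\gamma$, while $F_1$ uses the other edge.

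Now let the system be uniform on $\mathcal T(U)$, so that $F_1$ and $F_2$ are both uniform forests. For real $s$, let $\tau$ be the diagonal matrix with entries $\tanh(st_v)$, and let $\partial f(v)=f(e_v'^{+})-f(e_v^+)$. Both are set to zero at simple vertices. Since $e^{\pm a}=(1\pm\tanh a)\cosh a$, the weighted matrix-tree theorem gives
$$\EE e^{sW(F_1)}=\frac{\det(\Delta_U+\tau\partial)}{\det\Delta_U}\prod_v\cosh(st_v)=\det(\mathrm{Id}+M_s)\prod_v\cosh(st_v),\qquad M_s=\partial g_U\tau .$$
For $f=g_U(\cdot,w)$ we have $\sum_v\partial f(v)^2\le2\sum_e\nabla f(e)^2\le8\rho$. Hence $\|M_s\|_{\rm HS}^2\le16\rho Es^2$. For any real matrix $M$, applying $x\le e^{x-1}$ to the squared singular values of $\mathrm{Id}+M$ shows that $|\det(\mathrm{Id}+M)|\le\exp(\operatorname{tr}M+\frac12\|M\|^2_{\rm HS})$. As $M_{-s}=-M_s$, the traces cancel in the bound
$$\EE e^{s(W(F_1)-W(F_2))/2}\le\big(\EE e^{sW(F_1)}\,\EE e^{-sW(F_2)}\big)^{1/2}\le e^{9\rho Es^2}.$$
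Apply Markov's inequality, optimise in $s$, and sum over $I$. By \eqref{eq:rotor}, the number of systems in $\mathcal T(U)$ having a circuit with $\phi(\gamma)\ge\frac12$ is at most
\begin{equation}\label{eq:count}
2^{|U|}\,e^{-1/(144\rho E)}\,|\mathcal T(U)| .
\end{equation}

Let $R_0\subset R$ contain one vertex of each component. The systems in $\mathcal T(R_0)$ have one circuit per component, so the normalising constant is at least $\theta^{|R_0|}|\mathcal T(R_0)|$. Fix one of them, and let $d_x$ be the number of edges to $x\in R$ from the preceding vertex of $R$. Adding the vertices of $R$ in the order of the circuits, we get from \eqref{eq:green}
$$|\mathcal T(R)|\,/\,|\mathcal T(R_0)|\le\prod_{x\in R}2d_x\le(4|V|/|R|)^{|R|}.$$
Given a system in $\mathcal T(D)$, choose one vertex of $D$ on each circuit that avoids $R_0$, and call this set $R_1$. The system has weight $\theta^{|R_0|+|R_1|}$ and belongs to $\mathcal T(R\cup R_1)$. By \eqref{eq:green}, $|\mathcal T(R\cup R_1)|\le(2\rho)^{|R_1|}|\mathcal T(R)|$. Use \eqref{eq:count} with $U=R\cup R_1$ and sum over $R_1\subset D$.
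\end{proof}

\section{Proof of Theorem \ref{thm}}\label{s:proof}

\subsection{Scales and cells}
Put $\alpha=1/(100d)$. The scales $L_0<L_1<\cdots$ are powers of two, with
$$\ell_j=L_{j+1}/L_j\in[L_j^\alpha,L_j^{2\alpha}].$$
We shall choose, in this order, $L_0$, five levels $0<j_1<\dots<j_5$, then $1/n$, and finally $L$. Each is large in terms of the previous choices. The choices up to $j_4$ depend only on $d$ and $J$.

For $j<j_5$ take $\ell_j$ as small as possible. At later levels, the attainable values of $\log_2L_j$ form an interval of integers, and the ratio of its endpoints tends to infinity. So for large $L$ we can arrange that $L/600\le L_{k_*}\le L/300$ for some $k_*>j_5$.

A \emph{cell} of level $j$ is a cube $Q=x+[0,L_j)^d$ with $x\in L_j\Z^d$. Put $B_t(Q)=x+\Lambda_{tL_j}$. Let $Q^\circ$ and $Q^+$ be the cubes concentric with $Q$ of sides $2L_j$ and $3L_j$. The \emph{children} of $Q$ are the cells of level $j-1$ in $Q^+$. Cells of equal level are \emph{adjacent} if they share a face, and a \emph{chain} is a path for this relation. A \emph{patch} is a cube made of $500^d$ cells of equal level. Two cells are \emph{far apart} if no patch contains both. A set of cells that fits in no patch contains two cells that are far apart.

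The children of $Q$ outside any two patches form a connected set. Indeed, one of the $d\ge3$ axis-parallel lines through such a child avoids both patches. It leads to a coordinate hyperplane avoiding both, and the union of these hyperplanes is connected.

A class of cells is \emph{robust from level $i$} if, for each member of level greater than $i$, the children outside the class are covered by two patches. The \emph{core} of such a member is the largest connected set of its children in the class. It contains all children outside the two patches. The \emph{descendants} of a member are obtained by taking cores repeatedly. For a member of level $j$, they lie within distance $2L_j$ of it.

\begin{lemma}\label{lem:iso}
There is $\beta=\beta(d)>0$ with the following property. Let $Q$ be a member of level $j>i$ of a class that is robust from level $i$. Its descendants of level $i$ cover at least $99\%$ of $Q^\circ$. If they are split into two sets, each covering at least $5\%$ of $Q^\circ$, then at least $\beta(L_j/L_i)^{d-1}$ cells of the first set are adjacent to the second.
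\end{lemma}

\begin{proof}
Regard the two sets as colours. Call a pair of adjacent cells of level $i$ \emph{mixed} if they have different colours. We extend the colouring in stages $m=i,\dots,j-1$. Before stage $m$, all descendants of level $m$ are fully coloured.

Let $P$ be a descendant of level $m+1$, or $Q$ itself at the last stage. Then $P^+$ is coloured outside two patches. Around each of these patches that meets $P^\circ$, consider the dyadic cubical annuli with radii between $500L_m$ and $\sqrt{\ell_m}L_m$. At least $c\log\ell_m$ of them are fully coloured. So one of these contains at most $CI/\log\ell_m$ mixed pairs, where $I$ is the number of mixed pairs in $P^+$. By the $L^1$ Poincar\'e inequality, this annulus contains a cubical shell, one cell of level $i$ thick, on which all but $CI/\log\ell_m$ cells have the same colour. Paint everything enclosed by the shell in that colour. After this, $P^\circ$ is fully coloured.

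Treat the cells $P$ in $3^d$ batches with disjoint sets $P^+$. Stage $m$ then multiplies the number of mixed pairs by at most $1+C/\log\ell_m$, and paints a volume at most $C\ell_m^{-d/2}L_j^d$. For large $L_0$, all stages together multiply the number of mixed pairs by at most $2$ and paint at most $1\%$ of $Q^\circ$. At the end $Q^\circ$ is fully coloured. This gives the first assertion, and the isoperimetric inequality in a cube gives the second.
\end{proof}

\subsection{Switches}
Fix the edges that are not inside a box $B$. A \emph{switch} in $B$ is a set of three completions of the configuration inside $B$, with no loop inside $B$, of the following kind. Their paths pair the endpoints in the same way, except for four endpoints, on which they realise the three possible pairings. We say that the switch \emph{links} the two paths with these four endpoints.

The \emph{strands} of a cell $Q$ are the components of $\kappa_{B_{20}(Q)}$ that are paths and meet $B_{10}(Q)$. A cell $Q$ of level $i$ is \emph{roomy} if no loop lies inside $B_{20}(Q)$ and $Q$ has at most $\varepsilon_0(10L_i)^{d-1}$ strands. By Lemma~\ref{lem:route}, any two strands of a roomy cell that meet $B_5(Q)$ are linked by a switch in $B_{20}(Q)$ that contains the present completion.

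We add auxiliary randomness, independent of $\kappa$. For $i\in\{0,j_2\}$, \emph{flag} each cell of level $i$ independently with probability $1/L_i$. A flagged cell $Q$ is a \emph{candidate} if no other flagged cell of its level meets $B_{50}(Q)$. Write $B=B_{20}(Q)$, and let $E(B)$ be the set of lattice edges inside $B$. The candidate draws a uniform triple of subsets of $E(B)$. If the triple is a switch containing $\kappa\cap E(B)$, the candidate \emph{fires} with probability
$$\min(1,\lambda)^{|E(B)|}\,\lambda^{-|\kappa\cap E(B)|}.$$
A candidate of level $0$ is \emph{discarded} if it meets $B_{50}(Q')$ for a flagged cell $Q'$ of level $j_2$. The boxes of the remaining candidates are well separated. Those that fire, and their switches, are called \emph{active}.

An occupied vertex outside the active boxes is a \emph{plain site}. The \emph{network} has as vertices the plain sites and the active switches, each switch being located at the centre of its box. Its edges are obtained by cutting the loops at the plain sites, and at each switch along the two linked paths. Switches are adjacent only to plain sites.

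Orient each loop uniformly at random. Let $\mathcal H$ be generated by the flags, the active switches, the edges not inside active boxes, and the orientations of the network edges. The directed network is $\mathcal H$-measurable and is of the type considered in Section~\ref{s:best}, with the plain sites as its simple vertices. The firing probability cancels the factor $\lambda^{|\kappa\cap E(B)|}$ in each active box. Therefore
\begin{equation}\label{eq:law}
\text{given $\mathcal H$, the transition system has law proportional to }\theta^{\#\{\text{circuits}\}},\quad\theta=n/2 .
\end{equation}
Call an active switch \emph{shared} if the two paths it links lie on different loops. Changing the transition there merges these loops. So, given $\mathcal H$,
\begin{equation}\label{eq:shared}
\text{each active switch is shared with probability at most $n$.}
\end{equation}

\subsection{Sound cells}

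\begin{definition}
A cell $Q$ of level $j$ is \emph{regular} if the following conditions hold.
\begin{enumerate}[(R1)]
\item If $j\ge1$, its irregular children fit in one patch. Moreover, if $j\ge1$ and $\kappa$ meets $Q$, then $\kappa$ meets every child.
\item If $j\le j_3$, no loop lies inside $B_{20}(Q)$.
\item If $j\in\{0,j_2\}$, then $Q$ is roomy and no flagged cell of level $j$ meets $B_{100}(Q)$.
\item Suppose $(i,j)$ is $(0,j_1)$ or $(j_2,j_3)$. Let $X,Y$ be any disjoint sets of strands of $Q$ that both meet $B_5(P)$ for at least $\beta(L_j/L_i)^{d-1}$ roomy cells $P\subset B_5(Q)$ of level $i$. Then one of these cells fires with a switch linking $X$ to $Y$.
\end{enumerate}
A cell is \emph{sound} if it is regular and $\kappa$ meets it.
\end{definition}

By (R1), the unsound children of a sound cell fit in one patch.

\begin{lemma}\label{lem:regular}
A cell of level $j$ is irregular with probability at most $L_j^{-1/2}$.
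\end{lemma}

\begin{proof}
Regularity of $Q$ is determined by the edges and auxiliary variables in $B_{200}(Q)$. Let $p_j$ be the supremum of the probability of irregularity, given all the others.

The second part of (R1) fails with probability at most $C/L_j$, by Lemma~\ref{lem:hole}. Deleting a loop inside $B_{20}(Q)$ shows that (R2) fails with probability at most $nC^{L_j^d}$, which is at most $1/L_j$ for small $n$. By this bound and Lemma~\ref{lem:few}, (R3) fails with probability at most $C/L_j$.

For (R4), fix $\kappa$, $X$ and $Y$. Among the cells $P$ in question, choose $c(L_j/L_i)^{d-1}$ that are pairwise far apart. They fire with a switch linking $X$ to $Y$ independently, each with probability at least some $q(L_i)>0$. If $Q$ has at most $\varepsilon L_j^{d-1}$ strands, there are at most $3^{\varepsilon L_j^{d-1}}$ pairs $(X,Y)$. Choose $\varepsilon$ small in terms of $L_i$, and then $j$ large. A union bound and Lemma~\ref{lem:few} show that (R4) fails with probability at most $1/L_j$.

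Cells that are far apart have disjoint boxes $B_{200}$. Hence $p_0\le C/L_0$ and
$$p_{j+1}\le(3\ell_j)^{2d}p_j^2+C/L_{j+1}.$$
For large $L_0$, the lemma follows by induction.
\end{proof}

\begin{lemma}\label{lem:giant}
Let $(i,j)$ be $(0,j_1)$ or $(j_2,j_3)$. Let $Q$ be a member of level $j$ of a class of sound cells that is robust from level $i$. For each descendant $P$ of level $i$, choose an occupied vertex $y_P\in B_3(P)$. Consider the strands of $Q$ that contain these vertices. Join two of them if a cell of level $i$ in $B_5(Q)$ fires with a switch linking them. Then one connected class of strands contains $y_P$ for a set of cells $P$ covering more than $3/4$ of $Q^\circ$.
\end{lemma}

\begin{proof}
By (R2), each $y_P$ lies on a strand of $Q$. If the conclusion fails, we can group the connected classes into two sets $X,Y$, each accounting for at least $5\%$ of $Q^\circ$. For adjacent cells $P,P'$, both $y_P$ and $y_{P'}$ lie in $B_5(P)$. Lemma~\ref{lem:iso} and (R4) then give a switch linking $X$ to $Y$, a contradiction.
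\end{proof}

\subsection{Flows}
We apply Lemma~\ref{lem:giant} twice: to the whole network, and to a single loop.

\emph{The whole network.} The \emph{anchor} of a cell of level $0$ is its lexicographically first plain site, if it has one. A cell $Q$ of level $j_1$ is \emph{solid} if some component $\Gamma_Q$ of the network restricted to $B_{21}(Q)$ contains the anchors of more than $3/4$ of the cells of level $0$ in $Q^\circ$. Let $\nu_Q$ be the unit mass at the first of these anchors. For adjacent solid cells $Q,Q'$, the cubes $Q^\circ,Q'^\circ$ overlap in half their volume, so $\Gamma_Q$ and $\Gamma_{Q'}$ intersect. A cell of higher level is solid if its non-solid children are covered by two patches. For such a cell, set
\begin{equation}\label{eq:rec}
\Gamma_Q=\bigcup_{P\in\operatorname{core}(Q)}\Gamma_P,\qquad\nu_Q=\frac1{|\operatorname{core}(Q)|}\sum_{P\in\operatorname{core}(Q)}\nu_P .
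\end{equation}
All these objects are $\mathcal H$-measurable. The graph $\Gamma_Q$ lies in $B_{21}(Q)$, and $\nu_Q$ is supported on plain sites in $B_3(Q)$.

Near a sound cell of level $j_2$ there are, by (R3), no discarded candidates and no active boxes of level $j_2$. There every sound cell of level $0$ has an anchor, so every sound cell of level $j_1$ is solid by Lemma~\ref{lem:giant}. By induction, \emph{all sound cells of level at least $j_2$ are solid}.

\emph{A single loop.} Let $\gamma$ be a loop. A cell $P$ of level $j_2$ is \emph{$\gamma$-good} if it is sound and $\nu_P(\gamma)>0$. In that case fix a vertex $y_P$ of $\gamma$ in the support of $\nu_P$. A cell of higher level is $\gamma$-good if it is sound and its children that are not $\gamma$-good are covered by two patches. For cells above level $j_2$, cores in the good class and in the sound class are contained in the corresponding cores in the solid class.

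Let $Q$ be $\gamma$-good of level $j_3$, and apply Lemma~\ref{lem:giant} to the vertices $y_P$. The vertices in the large class belong to one component $\Gamma'_Q$ of the graph formed by the network edges of $\gamma$ in $B_{21}(Q)$. Let $\nu_Q'$ be the unit mass at one of them. Note that this vertex also lies in $\Gamma_Q$. As before, adjacent good cells have intersecting graphs $\Gamma'$. At higher levels, define $\Gamma'_Q$ and $\nu'_Q$ as in \eqref{eq:rec}, using good cores.

\begin{lemma}\label{lem:flow}
There is $A\ge1$, depending only on the choices up to $j_1$, such that:
\begin{enumerate}[(a)]
\item if solid cells $P,P'$ of level $j$ are joined by a chain of at most $(6\ell_j)^d$ solid cells, then $\En(\nu_P-\nu_{P'})\le A8^{-j}$ in the union of the graphs $\Gamma$ of the chain;
\item if $Q$ is solid and $v\in\Gamma_Q$, then $\En(\delta_v-\nu_Q)\le A$ in $\Gamma_Q$.
\end{enumerate}
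The same holds for $\gamma$-good cells of level at least $j_3$, with $\Gamma'$, $\nu'$ and a constant $A'\ge A$ depending only on the choices up to $j_3$. Moreover:
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item if $Q$ is $\gamma$-good of level $j\ge j_3$, then $\En(\nu_Q-\nu_Q')\le A'8^{-j}$ in $\Gamma_Q\cup\Gamma_Q'$.
\end{enumerate}
\end{lemma}

By averaging, the bound in (a) also holds for $\nu_P-\nu_Q$ if $P$ is joined by such chains to every cell in the core of $Q$.

\begin{proof}
Let $a_j$ be the supremum of $\En(\nu_Q-\nu_{Q'})$ in $\Gamma_Q\cup\Gamma_{Q'}$, over adjacent solid cells of level $j$. Then $a_{j_1}\le CL_{j_1}^d$.

For adjacent cells of level $j+1$, choose independent uniform cells in the two cores. Join them by correcting one coordinate at a time. Each cell is visited with probability at most $C\ell_j^{1-d}$. So the chain leaves the union of the cores with probability at most $C\ell_j^{1-d}$. When it does, replace it by any simple chain in that union, which is connected. Each adjacent pair is still used with probability at most $C\ell_j^{1-d}$. Add the flows of level $j$ along the chain and take the expectation. Their supports have bounded overlap, so, as $d\ge3$,
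$$a_{j+1}\le C\ell_j^{d}\,\ell_j^{2-2d}a_j\le\ell_j^{-1/2}a_j .$$
Thus $a_j\le a_{j_1}(L_{j_1}/L_j)^{1/2}$. The triangle inequality bounds the energy in (a) by $(6\ell_j)^{2d}a_j$, which proves (a). For (b), follow the descendants from $Q$ down to a cell of level $j_1$ whose graph contains $v$, and sum the square roots of the bounds from (a). The proof for good cells is identical.

Let $b_j$ be the supremum of the energies in (c). By (b), $b_{j_3}\le A$. At level $j+1$, the difference $\nu'_Q-\nu_Q$ is the average over the good core of $(\nu'_P-\nu_P)+(\nu_P-\nu_Q)$. The flows for the first terms have bounded overlap. Hence
$$\sqrt{b_{j+1}}\le C\ell_j^{-d/2}\sqrt{b_j}+\sqrt{A8^{-j}}\le\tfrac14\sqrt{b_j}+\sqrt{A8^{-j}},$$
which gives (c).
\end{proof}

\subsection{A loop is unlikely to cover one tree and avoid another}

\begin{definition}
A \emph{$\gamma$-tree} is a complete binary tree of sound cells with leaves of level $j_2$, such that:
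\begin{itemize}
\item the two offspring of a node $Q$ are children of $Q$ and are far apart;
\item each node $Q$ has a $\gamma$-good \emph{companion} $\hat Q$, equal or adjacent to $Q$;
\item for each offspring $P$ of $Q$, a chain of $\gamma$-good cells in $Q^+\cup\hat Q^+$ joins $\hat P$ to the good core of $\hat Q$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:tree}
Let $Q$ be a sound cell of level at least $j_2$ that is not $\gamma$-good, and let $\hat Q$ be an adjacent $\gamma$-good cell. Then $Q$ is the root of a $\gamma$-tree, with companion $\hat Q$, whose leaves $P$ satisfy $\nu_P(\gamma)=0$.
\end{lemma}

\begin{proof}
This is clear at level $j_2$. At a higher level, let $U$ be the set of cells joined to the good core of $\hat Q$ by good chains in $Q^+\cup\hat Q^+$. Consider the children of $Q$ that are sound, not good, and adjacent to $U$.

Suppose they fit in a patch. Remove this patch, and a patch covering the unsound children. The remaining children form a connected set, which meets $U$ because $\hat Q\subset Q^+$. Any of them that is adjacent to $U$ is good, and so belongs to $U$. Hence they are all good, and $Q$ is good, a contradiction. So two of the children under consideration are far apart. Apply induction to them, with companions in $U$.
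\end{proof}

For a cell $Q$ of level $k+1>j_4$, let $\mathsf{Split}(Q)$ be the event that there are a loop $\gamma$ and two $\gamma$-trees $T,T'$ such that:
\begin{itemize}
\item their roots are children of $Q$, and the companions of the roots are joined by a chain of $\gamma$-good children of $Q$;
\item $\nu_P(\gamma)=0$ for every leaf $P$ of $T$, and $\nu_P(\gamma)=1$ for every leaf $P$ of $T'$.
\end{itemize}

\begin{proposition}\label{prop:split}
$\PP(\mathsf{Split}(Q))\le\exp(-2^k)$.
\end{proposition}

\begin{proof}
Recall that $\log L_j\le(1+2\alpha)^j\log L_0$. For large $j_2$, the number of possible positions of the nodes of $T$ and $T'$ is therefore at most
$$\prod_{j=j_2}^k(3\ell_j)^{d2^{k-j+1}}\le\exp(2^k).$$
Fix these positions, but not the companions. Within either tree, the boxes $B_{30}$ of nodes of equal level are disjoint. Condition on $\mathcal H$. We may assume that all leaves are solid, and we put
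$$\phi=2^{j_2-k}\Big(\sum_{P\text{ leaf of }T'}\nu_P-\sum_{P\text{ leaf of }T}\nu_P\Big).$$
Let $D$ be the set of plain sites in the boxes $B_{30}$ of the nodes of level $j_4$, so that $|D|\le C2^{k-j_4}L_{j_4}^d$. Let $H$ be the part of the network formed by the loops that meet $D$.

\emph{Step 1: a property of $H$.} Suppose that the event occurs with these nodes. Then $\phi(\gamma)=1$. We claim that $\phi=\psi_1+\psi_2$, where for $i=1,2$ there are vertex sets $R_i\subset S_i$ in $H$ and a number $\rho_i\in[1,CA']$ with the following properties.
\begin{enumerate}[(i)]
\item $R_i$ and the support of $\psi_i$ consist of plain sites of $S_i$, and $S_i$ contains all neighbours in $H$ of its switches.
\item $(8|S_i|/|R_i|)^{|R_i|}\le\exp(2^k)$.
\item In the subgraph of $H$ induced by $S_i$, every vertex has resistance at most $\rho_i$ to $R_i$, and $144\rho_i\,\En(\psi_i)\le2^{-k}/5$.
\end{enumerate}

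Let $T_j,T_j'$ be the sets of nodes of level $j$, and put
$$\phi_j=2^{j-k}\Big(\sum_{P\in T_j'}\nu_{\hat P}-\sum_{P\in T_j}\nu_{\hat P}\Big).$$
For $j\ge j_4$, define $\phi'_j$ in the same way with $\nu'$. The difference $\phi_j-\phi_{j+1}$ is $2^{j-k}$ times a sum of $2^{k-j+1}$ terms, one for each node and its parent. By Lemma~\ref{lem:flow}(a), each term has a flow of energy at most $A8^{-j}$ in the box $B_{30}$ of the parent. At most four of these flows use any edge. So
\begin{equation}\label{eq:level}
\En(\phi_j-\phi_{j+1})\le CA\,2^{-k}4^{-j}.
\end{equation}
The same bound with $j=j_2$ holds for $\phi-\phi_{j_2}$.

Take $\psi_1=\phi-\phi_{j_4}$. Summing square roots gives $\En(\psi_1)\le CA2^{-k}4^{-j_2}$. The graphs $\Gamma$ used here lie in $H$, since each of their edges has an endpoint in $D$. Let $S_1$ consist of their vertices, together with the neighbours required by (i). Let $R_1$ contain one site from the support of $\nu_{\hat P}$ for each node $P$ of level $j_4$. Using Lemma~\ref{lem:flow}(b), and then (a) along the ancestors, we can take $\rho_1=CA$. As $A$ does not depend on $j_2$, property (iii) holds for large $j_2$. Also $|S_1|/|R_1|\le CL_{j_4}^d$ and $|R_1|\le2^{k-j_4+1}$, which gives (ii).

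Take $\psi_2=\phi_{j_4}$, and write
$$\psi_2=(\phi_{j_4}-\phi_{j_4}')+\sum_{j=j_4}^{k-1}(\phi_j'-\phi_{j+1}')+\phi_k' .$$
Use Lemma~\ref{lem:flow}(c) for the first term, the analogue of \eqref{eq:level} for the sum, and the chain between the companions of the roots for the last term. This gives $\En(\psi_2)\le CA'2^{-k}4^{-j_4}$. The graphs used are the $\Gamma_{\hat P}$ of level $j_4$ and various graphs $\Gamma'$. The latter lie in $H$ because $\gamma$ meets $D$. Define $S_2$ from these graphs as before, and let $R_2$ be a single plain site of $S_2$. By Lemma~\ref{lem:flow} we can take $\rho_2=CA'$. As $A'$ does not depend on $j_4$, property (iii) holds for large $j_4$. Property (ii) follows from $|S_2|\le CL_{k+1}^d$. The claim is proved.

\emph{Step 2: the probability estimate.} The existence of objects with $\psi_1+\psi_2=\phi$ and (i)--(iii) depends only on $\mathcal H$ and $H$. Condition also on $H$. If such objects exist, choose them as functions of $\mathcal H$ and $H$ alone. Whatever this choice is, a loop with $\phi(\gamma)=1$ has $\psi_i(\gamma)\ge\frac12$ for some $i$.

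By \eqref{eq:law}, the transition system of $H$ now has law proportional to $\theta^{\#\{\text{circuits}\}}$, subject to all circuits meeting $D$. Fix $i$, and condition further on the transitions outside $S_i$. Discard the circuits that avoid $S_i$, and replace each trail between successive visits to $S_i$ by one edge. We obtain a directed graph on $S_i$ that contains the subgraph of $H$ induced by $S_i$.

Move each remaining site of $D\setminus S_i$ forwards to the next vertex of $S_i$. By (i) this vertex is a plain site, so the move does not change the constraint on the circuits. Lemma~\ref{lem:best} now applies. For small $n$ we have $(1+4\theta\rho_i)^{|D|}\le\exp(2^k)$, uniformly in $k$. Hence the conditional probability of a loop with $\psi_i(\gamma)\ge\frac12$ is at most $\exp(2^k+2^k-5\cdot2^k)$. Summing over $i$ and over the positions of the nodes finishes the proof.
\end{proof}

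\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $Q_*=[0,L_{k_*})^d$, so that $B_{300}(Q_*)\subset\Lambda_L$. Choose $x\in Q_*$ uniformly and independently of everything else. Let $Q_k$ be the cell of level $k$ containing $x$.

Call a cell $P$ \emph{calm} if no switch located in $B_{21}(P)$ is shared. If $P$ is solid and calm, the connected graph $\Gamma_P$ lies on a single loop. Consider the following events.
\begin{enumerate}[(E1)]
\item $Q_*$ is sound, and all children of $Q_{k+1}$ are regular for $j_5\le k<k_*$.
\item $\mathsf{Split}(Q_{k+1})$ fails for $j_5\le k<k_*$.
\item $Q_{j_5}$ is calm, and for each $k\ge j_5$ at least half of the cells of level $j_2$ in $Q_k$ are calm.
\end{enumerate}
By Lemmas~\ref{lem:hole} and~\ref{lem:regular} and Proposition~\ref{prop:split}, the probability that (E1) or (E2) fails is at most
$$Cn^{-1}e^{-cL}+\sum_{k\ge j_5}\big(CL_k^{-1/4}+\exp(-2^k)\big).$$
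Given the configuration and the switches, the proportion of non-calm cells of level $j_2$ in $Q_k$ is a martingale as $k$ decreases. By Doob's maximal inequality and \eqref{eq:shared}, (E3) fails with probability at most $CL_{j_5}^dn$. Choose $j_5$ large, then $n$ small, then $L$ large. All three events then hold with probability at least $1-\delta$, and we assume from now on that they do. Applying (R1) from the top level down, all the cells in (E1) are sound.

The graph $\Gamma_{Q_{j_5}}$ lies on a single loop $\gamma$. It contains the support of $\nu_P$ for every descendant $P$ of $Q_{j_5}$ of level $j_2$ in the sound class. So these descendants are $\gamma$-good, and by induction on the level $Q_{j_5}$ is $\gamma$-good.

Suppose that $Q_k$ is $\gamma$-good, with $j_5\le k<k_*$. We show that $Q_{k+1}$ is too. Call a cell of level $j_2$ in $Q_k$ \emph{nice} if it is calm and the nested cells from $Q_k$ down to it each lie in the good core of the previous one. The proportion of nice cells in $Q_k$ is at least $\frac12-2\sum_j(500/\ell_j)^d\ge\frac13$. If this proportion is at least $p$ in a cell of level $j+1$, then the subcells of level $j$ in which it is at least $p-2(500/\ell_j)^d$ do not fit in a patch. Choosing two of them far apart and iterating, we obtain a $\gamma$-tree $T'$ rooted at $Q_k$, in which each node is its own companion and all leaves are nice. Each leaf $P$ is calm and $\gamma$-good, so $\nu_P(\gamma)=1$.

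Suppose that some child of $Q_{k+1}$ is not $\gamma$-good. Take the first such cell on a chain of children from $Q_k$ to it. Lemma~\ref{lem:tree} gives a tree $T$ which, together with $T'$, realises $\mathsf{Split}(Q_{k+1})$. This contradicts (E2). So all children of $Q_{k+1}$ are $\gamma$-good, and hence so is $Q_{k+1}$.

It follows that $Q_*$ is $\gamma$-good. By Lemma~\ref{lem:iso}, the loop $\gamma$ meets $B_3(P)$ for at least $99\%$ of the cells $P$ of level $j_2$ in $Q_*^\circ$. So it has at least $c(L/L_{j_2})^d$ vertices in $\Lambda_L$. Since $L_{j_2}$ depends only on $d$ and $J$, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $\lambda>1/\mu$ and let $n$ be small. By Theorem~\ref{thm} and averaging over $x$, the exponential moments of $|\mathcal P_x|$ are not uniformly bounded at $\lambda$.

The same holds at every $\lambda'>\lambda$. Indeed, a configuration has as many edges as occupied vertices. So $(\lambda/\lambda')^{|\kappa|}$ is the probability that all its vertices survive site percolation with parameter $\lambda/\lambda'$. Consequently $\PP_{G,\lambda,n}$ is a mixture of the measures $\PP_{G',\lambda',n}$ over domains $G'\subset G$, and a uniform bound at $\lambda'$ would imply one at $\lambda$. Hence $\lambda_c(n)\le\lambda$. Together with $\lambda_c(n)>1/\mu$ from \cite{T18}, this proves the first assertion.

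On the torus, Theorem~\ref{thm} and translation invariance give $\PP(|\mathcal P_0|\ge c_0L^d)\ge c$ when $L$ is comparable to the side. For each $m$, the event that the component of the origin has at least $m$ edges is local. Passing to the limit and letting $m\to\infty$ proves the second assertion.
\end{proof}

\end{document}
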